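\documentclass[11pt, oneside]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}
\usepackage[a4paper, total={6.5in, 8.6in}]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}

\title{Parabolicity of stable minimal surfaces with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Meeks--Rosenberg that a complete, two-sided, stable minimal surface with boundary in $\R^3$ is $\delta$-parabolic. In fact this holds for every complete surface on which $-\Delta+aK\geq0$ for some $a>\frac14$, and the constant $\frac14$ is optimal. We also prove the conjecture of Ros that a complete one-sided stable minimal surface with compact boundary has finite total curvature.
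\end{abstract}

\maketitle

\noindent\textbf{Use of AI.} This paper was written by an AI system, starting from Lynch's preprint~\cite{Lynch}. It has not been checked by a human referee.

\section{Introduction}

A recurring theme in the theory of surfaces is that a lower bound for curvature restricts the conformal type. The classical instance is that a complete surface with Gauss curvature $K\geq0$ carries no nonconstant bounded subharmonic function~\cite{Huber}. Meeks--Rosenberg~\cite{MeeksRosenberg} found the form this statement takes when there is a boundary. Let $\Sigma$ be a connected Riemannian surface with nonempty boundary which is complete as a metric space, and write
\[
d=\dist(\cdot,\partial\Sigma),\qquad \Sigma(\delta)=\{d\geq\delta\}.
\]
One calls $\Sigma$ \emph{$\delta$-parabolic} if, for every $\delta>0$, bounded harmonic functions on $\Sigma(\delta)$ are determined by their boundary values. In their work on the maximum principle at infinity, Meeks--Rosenberg showed that $K\geq0$ implies $\delta$-parabolicity. One cannot take $\delta=0$, even for flat surfaces (see Example~\ref{examples}).

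Minimal surfaces in $\R^3$ have $K\leq0$, but stability often serves as a substitute for nonnegative curvature. Meeks and Rosenberg conjectured that a complete stable minimal surface with boundary is $\delta$-parabolic; see the list of open problems in \cite{MeeksPerez}. In this paper we prove their conjecture for two-sided surfaces, and determine how much stability is needed. Let us call a surface \emph{$a$-stable} if
\begin{equation}\label{a stable}
\int_\Sigma |\nabla\psi|^2+aK\psi^2\geq0
\end{equation}
for every Lipschitz function $\psi$ with compact support in its interior.

Our main result is the following. It makes no assumption on the topology, the area growth, or the geometry of the boundary.

\begin{theorem}\label{main}
Let $\Sigma$ be a complete connected surface with nonempty boundary which is $a$-stable for some $a>\frac14$, and let $\delta>0$. If $f$ is continuous and bounded above on $\Sigma(\delta)$, and subharmonic on $\{d>\delta\}$, then
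\[
\sup_{\Sigma(\delta)}f=\sup_{\{d=\delta\}}f.
\]
In particular, $\Sigma$ is $\delta$-parabolic. The conclusion can fail when $a=\frac14$.
\end{theorem}

Consider a two-sided surface in a three-manifold $N$, with unit normal $\nu$, second fundamental form $A$ and mean curvature $H=\operatorname{tr}A$. By the Gauss equation, the potential in its Jacobi operator is
\[
\Ric_N(\nu,\nu)+|A|^2=\tfrac12\big(R_N+|A|^2+H^2\big)-K.
\]
If $R_N+\frac32H^2\geq0$, then nonnegativity of that operator implies \eqref{a stable} with $a=1$.

\begin{corollary}\label{MR}
Every complete, two-sided, stable minimal surface with nonempty boundary immersed in $\R^3$ is $\delta$-parabolic. The same is true in any three-manifold with $R_N\geq0$, and for strongly stable surfaces of constant mean curvature whenever $R_N+\frac32H^2\geq0$.
\end{corollary}

Letting $\delta\downarrow0$ gives a maximum principle on the whole surface.

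\begin{corollary}\label{max principle}
Let $\Sigma$ be as in Theorem~\ref{main}. Every uniformly continuous subharmonic function $f$ which is bounded above satisfies $\sup_\Sigma f=\sup_{\partial\Sigma}f$.
\end{corollary}

For example, if a complete two-sided stable minimal surface with boundary lies to one side of a plane, then it comes no closer to that plane than its boundary does. The immersion need not be proper.

In Euclidean space we also obtain an explicit estimate.

\begin{theorem}\label{Green}
Let $\Sigma\to\R^3$ be a complete, connected, two-sided, stable minimal immersion with nonempty boundary. Let $W\subset\Sigma(\delta)$ be a smooth compact domain and $o$ an interior point of $W$ with $A(o)\neq0$. Then the Green's function $G$ and the harmonic measure $\mu$ of $W$ at $o$ satisfy
\[
\frac25\int_W G|A|^2+2\int_{\partial W}\log\frac{d}{\delta}\,d\mu\leq\log\frac{C}{\delta^2|A(o)|^2},
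\]
where $C$ is universal.
\end{theorem}

Finally, we settle a conjecture of Ros, which is also recorded in \cite{MeeksPerez}. For a one-sided surface, stability means that the second variation of area is nonnegative on normal vector fields with compact support in the interior.

\begin{theorem}\label{one sided}
Every complete, connected, stable minimal surface with compact boundary immersed in $\R^3$ has finite total curvature, whether or not it is two-sided.
\end{theorem}

\subsection{Parabolicity theorems}
When there is no boundary, the conformal type of a stable surface is well understood. Complete two-sided stable minimal surfaces in $\R^3$ are planes, by do Carmo--Peng~\cite{doCarmoPeng}, Fischer-Colbrie--Schoen~\cite{FischerColbrieSchoen} and Pogorelov~\cite{Pogorelov}. Complete noncompact $a$-stable surfaces with $a>\frac14$ are parabolic, by Kawai~\cite{Kawai} when $K\leq0$ and by Castillon~\cite{Castillon} in general. Stability outside a compact set was treated by Fischer-Colbrie~\cite{FischerColbrie}, to whom the two-sided case of Theorem~\ref{one sided} is due; see also \cite{BerardCastillon}. Ros~\cite{Ros} showed that there are no complete one-sided stable minimal surfaces without boundary in $\R^3$, and that one-sided surfaces of finite index without boundary have finite total curvature.

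For minimal surfaces with noncompact boundary, the results we know of rest on extrinsic hypotheses. Collin--Kusner--Meeks--Rosenberg~\cite{CKMR} proved that properly immersed minimal surfaces in a half-space are parabolic. L\'opez--P\'erez~\cite{LopezPerez} treated proper surfaces above a sublinear graph, under a restriction on the Gauss map which cannot simply be dropped~\cite{AlarconLopez}. Neel~\cite{Neel} proved that minimal graphs with boundary are parabolic. These theorems allow $\delta=0$, so they are not contained in ours.

\subsection{The proof}
On an $a$-stable surface there is a positive solution of $\Delta u=aKu$, and the metric $h=u^{2/a}g$ has nonnegative curvature. This observation goes back to \cite{FischerColbrie}. It does not reduce Theorem~\ref{main} to the case $K\geq0$, because $u$ may be arbitrarily large or small along a noncompact boundary. A collar of fixed width for $h$ then has nothing to do with a collar of fixed width for $g$.

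We overcome this using the strategy of Lynch~\cite{Lynch}, who proved a Cheng--Yau estimate for positive Jacobi fields. He first proves the estimate in the conformal metric, and then returns to $g$ by a distance comparison in which the weight cancels. The result is independent of the size and oscillation of $u$.

In \cite{Lynch}, Simons' identity provides pointwise control of $\nabla\log u$. An abstract surface has no such identity, and we only obtain an estimate in the mean (Proposition~\ref{mean estimate}). If the universal cover is the hyperbolic plane and $g=e^{2X}g_{\mathrm{hyp}}$, the estimate says that
\begin{equation}\label{X intro}
\text{local averages of $X$ are at least $\log\delta-C$ in regions where $d\geq\delta$.}
\end{equation}

In terms of the hyperbolic metric, \eqref{a stable} reads
\begin{equation}\label{hyperbolic stability}
a\int\psi^2+a\int X\Delta(\psi^2)\leq\int|\nabla\psi|^2.
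\end{equation}
If Theorem~\ref{main} fails, then $\{d>\delta\}$ is large enough to support functions $\psi$ whose Rayleigh quotient approaches $\frac14$, the bottom of the hyperbolic spectrum. We can also arrange that $\psi^2$ is subharmonic outside a fixed ball. The one-sided bound \eqref{X intro} then controls the middle term in \eqref{hyperbolic stability}, which forces $a\leq\frac14$.

For minimal surfaces in $\R^3$ no conformal change is needed. There Lynch's Bochner--Simons inequality supplies a superharmonic function which dominates $\log d$, and this leads to a much shorter proof.

\subsection{Outline}
Section~\ref{sec estimate} contains the distance comparison and the estimate in the mean. Theorem~\ref{main} is proved in Section~\ref{sec proof}. In Section~\ref{sec Euclidean} we give the shorter argument in $\R^3$ and prove Theorem~\ref{Green}. Section~\ref{sec one sided} proves Theorem~\ref{one sided}, by using the test functions of \cite{Ros} to reduce it to the two-sided case. Two standard tools are recalled in Appendices~\ref{geodesics} and~\ref{averaging}.

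\subsection{Further questions}
We have not been able to answer the following.

\begin{question}[One-sided surfaces]
Is a complete one-sided stable minimal surface in $\R^3$ with noncompact boundary $\delta$-parabolic?
\end{question}

Theorem~\ref{main} applies when the two-sided cover is stable, but in general there is no positive Jacobi field to work with.

\begin{question}[Removing the collar]
Is every properly embedded stable minimal surface with boundary in $\R^3$ parabolic?
\end{question}

\section{The Cheng--Yau estimate in the mean}\label{sec estimate}

Let $(M,g)$ be a connected noncompact surface without boundary, not necessarily complete, which is $a$-stable for some $a>\frac14$. A path is \emph{divergent} if it eventually leaves every compact set. We write $d_g(p)$ for the infimum of the $g$-lengths of divergent paths starting at $p$.

By \cite[Theorem 1]{FischerColbrieSchoen}, whose proof does not use completeness, $a$-stability is equivalent to the existence of a positive solution of $\Delta u=aKu$. In particular it passes to covering spaces. Set
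\[
\phi=\frac1a\log u,\qquad h=e^{2\phi}g.
\]
Then $\Delta\phi=K-a|\nabla\phi|^2$, and so
\begin{equation}\label{Kh}
K_h=e^{-2\phi}(K-\Delta\phi)=a|d\phi|_h^2.
\end{equation}

If $L=d_h(p)$ is finite, there is a divergent $h$-geodesic $\gamma:[0,L)\to M$ of unit $h$-speed starting at $p$. It minimizes on every compact subinterval, and $d_h(\gamma(t))=L-t$ (see Appendix~\ref{geodesics}). The next lemma is modelled on \cite[Lemma 3.2]{Lynch}. Related arguments appear in \cite{CatinoMastroliaRoncoroni, ElbertNelliRosenberg}.

\begin{lemma}\label{distance comparison}
For $0<t<L$ we have
\[
d_g(\gamma(t))\leq C\,\frac{L^2}{t}\,e^{-\phi(\gamma(t))},
\]
where $C$ depends only on $a$.
\end{lemma}

\begin{proof}
By the second variation of length and \eqref{Kh}, every compactly supported Lipschitz function $v$ on $(0,L)$ satisfies
\[
\int_0^L v_t^2\,dt\geq a\int_0^L\phi_t^2v^2\,dt,
\]
where $\phi$ stands for $\phi\circ\gamma$. We change variables by setting
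\[
\tau=\log\frac{t}{L-t},\qquad J=\frac{dt}{d\tau}=\frac{L}{4\cosh^2(\tau/2)},\qquad v=\sqrt J\,\xi.
\]
The left-hand side becomes $\int(\xi_\tau-\frac12\tanh(\tau/2)\xi)^2\,d\tau$. Integrating the cross-term by parts gives
\[
\int_\R\Big(\xi_\tau^2+\frac14\xi^2\Big)\,d\tau\geq a\int_\R\phi_\tau^2\xi^2\,d\tau,
\]
and by Fatou's lemma this holds for all $\xi\in H^1(\R)$.

Let $I$ be an interval of length $\ell$ and take $\xi=e^{-\dist(\tau,I)/2}$. With $b=1/(2\sqrt a)$ we obtain $\int_I\phi_\tau^2\leq b^2(\ell+4)$. By Cauchy--Schwarz, the oscillation of $\phi$ on $I$ is at most $b(\ell+2)$. The $g$-length of $\gamma|_{[t,L)}$ is therefore
\[
\int_\tau^\infty e^{-\phi(\tau')}J(\tau')\,d\tau'
\leq e^{-\phi(\tau)+2b-b\tau}\int_\R e^{b\tau'}J(\tau')\,d\tau'
=CLe^{-\phi(\tau)-b\tau}.
\]
The last integral converges because $b<1$. Since $e^{-b\tau}\leq L/t$, the claim follows.
\end{proof}

Write $\D_R=\{|z|<R\}$ and $\D=\D_1$. If a metric $e^{2w}|dz|^2$ on $\D$ has nonnegative curvature, the Cheng--Yau estimate bounds $w$ from below by the logarithm of the distance to $\partial\D$, up to a constant. We now show that an averaged form of this bound survives for $a$-stable metrics.

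\begin{proposition}\label{mean estimate}
Let $g=e^{2w}|dz|^2$ be an $a$-stable metric on $\D$, with $a>\frac14$, and suppose $d_g\geq\delta$ on $\D_{1/2}$. Let $k$ be a smooth probability density supported in $\D_{1/8}$. Then
\[
\int kw\geq\log\delta-C,
\]
where $C$ depends only on $a$ and $k$.
\end{proposition}

\begin{proof}
In this proof unadorned derivatives and integrals are Euclidean, and constants depend only on $a$ and $k$. We rescale $g$ so that $\delta=1$, and multiply $u$ by a constant so that $\int k\phi=0$. Write $h=e^{2\sigma}|dz|^2$, where $\sigma=w+\phi$. Then $\int kw=\int k\sigma$, and we may assume this number is nonpositive. By \eqref{Kh},
\begin{equation}\label{sigma}
-\Delta\sigma=a|\nabla\phi|^2.
\end{equation}

Since $K_h\geq0$, every positive harmonic function $f$ satisfies $|d\log f|_h\leq C/d_h$, by Cheng--Yau~\cite{ChengYau}. Taking $f=2+\operatorname{Re}z$ gives
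\begin{equation}\label{CY}
d_h\leq C_0e^\sigma
\end{equation}
on $\D$, for a universal $C_0\geq1$.

For $\frac14\leq R\leq\frac12$ we define $m(R)=-\inf_{\D_R}\sigma$, which is nonnegative. Fix $R<\frac12$ and set
\[
r=\frac14\Big(\frac12-R\Big),\qquad E=\int_{\D_{R+r}}|\nabla\phi|^2.
\]
We will bound $m(R)$ in terms of $\sqrt E$, and $E$ in terms of $m(R+2r)$.

Let $z\in\D_R$ and $L=d_h(z)$, and let $\gamma$ be the divergent $h$-geodesic from $z$ considered above. By \eqref{CY}, its Euclidean speed is at most $C_0/(L-t)$. Hence $|\gamma(t)-z|\leq2C_0t/L$ for $t\leq L/2$. For each $s\in[r/2,r]$ the geodesic meets the circle $\mathcal C_s$ of radius $s$ about $z$, and it does so at a time $t\geq rL/(4C_0)$. At that point $d_g\geq1$, so Lemma~\ref{distance comparison} and \eqref{CY} give $\phi(\gamma(t))\leq\sigma(z)+\log(C/r)$. Consequently
\[
\max_{\mathcal C_s}\phi\leq\sigma(z)+\log\frac Cr+\int_{\mathcal C_s}|\nabla\phi|.
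\]
Let $\bar\phi$ be the mean of $\phi$ over the annulus swept out by these circles. Integrating in $s$ and using Cauchy--Schwarz, we find
\[
\bar\phi\leq\sigma(z)+\log\frac Cr+C\sqrt E.
\]
On the other hand, the Poincar\'e inequality and $\int k\phi=0$ give
\[
|\bar\phi|\leq\frac Cr\|\phi\|_{L^2(\D_{R+r})}\leq\frac Cr\sqrt E.
\]
Since $z\in\D_R$ was arbitrary, we conclude that
\begin{equation}\label{m by E}
m(R)\leq\frac Cr\big(1+\sqrt E\big).
\end{equation}

Next, $\sigma+m(R+2r)$ is nonnegative on $\D_{R+2r}$, so by \eqref{sigma} it dominates the Green potential of $a|\nabla\phi|^2$ on that disc. The Green's function is at least $r/C$ on $\D_{1/8}\times\D_{R+r}$. Integrating against $k$ and using $\int k\sigma\leq0$ yields
\begin{equation}\label{E by m}
rE\leq Cm(R+2r).
\end{equation}

Let $\Lambda$ be the maximum of $(\frac12-R)^3m(R)$ over $[\frac14,\frac12]$. Then $m(R+2r)\leq\Lambda(2r)^{-3}$, and \eqref{m by E} and \eqref{E by m} combine to give
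\[
\Big(\frac12-R\Big)^3m(R)\leq C+C\sqrt\Lambda.
\]
This holds for every $R$, so $\Lambda\leq C$. Therefore $\int kw=\int k\sigma\geq-m(\frac14)\geq-C$.
\end{proof}

\section{Application of the stability inequality}\label{sec proof}

In this section $\D$ carries the metric $g_{\mathrm{hyp}}$ of curvature $-1$. Unadorned distances, balls, derivatives and integrals on $\D$ refer to this metric. The function $\Gamma=\log(1/|z|)$ satisfies
\begin{equation}\label{Gamma}
|\nabla\log\Gamma|=\frac{\sinh\Gamma}{\Gamma}\to1\quad\text{as }|z|\to1,
\qquad
\int_{\D\setminus B(0,1)}\Gamma=\infty.
\end{equation}
Our test functions will be truncations of $\sqrt\Gamma$. The following lemma provides the function used to truncate.

\begin{lemma}\label{potential}
Let $F\subset\D$ be a nonempty closed set, each point of which is the start of a divergent path in $F$. Suppose there is a continuous subharmonic function $v:\D\to[0,1]$ with $v=0$ on $F$ and $\sup v=1$. Then, after an automorphism of $\D$, there is a continuous function $P\geq0$ on $\D$ such that:
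\begin{enumerate}[\rm(i)]
\item $P$ is harmonic on $B(0,2)$ and on $\{P<\Gamma\}$;
\item $P\geq\Gamma$ at every point within distance $2$ of $F$;
\item the mean of $P/\Gamma$ on each circle centred at $0$ is at most $\frac12$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\dist(z,F)\leq3$, then $F$ contains a path from $\overline{B(z,3)}$ to $\partial B(z,4)$. By Beurling's projection theorem~\cite[Chapter 3]{Ahlfors}, the harmonic measure of this path at $z$ is at least that of a radial segment joining the two circles. So there is a universal $c_0\in(0,1)$ such that
\begin{equation}\label{Beurling}
f(z)\geq c_0\inf_{F\cap B(z,4)}f
\end{equation}
for every nonnegative superharmonic function $f$ on $\D$. There is also a universal $c_1\in(0,1)$ such that $\Gamma\geq c_1\Gamma(z)$ on $B(z,4)$ whenever $\dist(z,0)\geq1$. Set $\lambda=1/(c_0c_1)$, and choose the origin so that
\[
1-v(0)\leq\frac1{2\lambda}.
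\]
Applying \eqref{Beurling} to $1-v$ shows that $\dist(0,F)>3$.

Let $\Omega$ be the component of $\D\setminus F$ containing $0$. It is regular for the Dirichlet problem, since each boundary point lies on a nondegenerate continuum in its complement. Let $\Gamma_\Omega$ be its Green's function with the same singularity as $\Gamma$, extended by zero, and let $\mu$ be its harmonic measure at $0$. We define
\[
P(z)=\lambda\big(\Gamma(z)-\Gamma_\Omega(z)\big)
=\lambda\int_{\partial\Omega\cap\D}\log\left|\frac{1-\bar\zeta z}{z-\zeta}\right|d\mu(\zeta).
\]
The second equality is the usual representation of the Green's function (see \cite[Chapter 4]{Ransford}). The function $P$ is continuous, nonnegative and superharmonic on $\D$. It is harmonic on $\Omega$ and equals $\lambda\Gamma$ off $\Omega$, which gives (i).

If $\dist(z,F)\leq2$ then $\dist(z,0)\geq1$, and \eqref{Beurling} gives $P(z)\geq c_0c_1\lambda\Gamma(z)=\Gamma(z)$. This is (ii).

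The mean of the kernel over $|z|=r$ is $-\log\max\{r,|\zeta|\}$, which is at most $\log(1/r)$. Since $v\leq1$ and $v$ vanishes on $\partial\Omega\cap\D$, we also have $\mu(\partial\Omega\cap\D)\leq1-v(0)$. These two facts give (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose the conclusion fails. Take the positive part of $f-\sup_{\{d=\delta\}}f$, extend it by zero, and normalise. This gives a continuous subharmonic function $v$ on the interior of $\Sigma$ with $0\leq v\leq1$, $\sup v=1$, and $v=0$ on $\{d\leq\delta\}$. As $v$ is bounded and nonconstant, the universal cover of the interior is conformally $\D$. We lift $g$, $d$ and $v$ to $\D$, and write $g=e^{2X}g_{\mathrm{hyp}}$.

By completeness, a divergent path of finite $g$-length in $\D$ projects to a path which converges to $\partial\Sigma$. Conversely, a shortest path to $\partial\Sigma$ lifts to a divergent path along which $d$ decreases. Thus $d=d_g$, and Lemma~\ref{potential} applies to $F=\{d\leq\delta\}$. Let $P$ be the function it provides. The lifted metric is $a$-stable and $Ke^{2X}=-1-\Delta X$, so \eqref{hyperbolic stability} holds whenever $\psi$ is Lipschitz with compact support and $\psi^2\in C^2$.

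Fix $0<\varepsilon<\frac15$ so small that
\begin{equation}\label{epsilon}
a':=\tfrac14(1+\varepsilon)^2\cosh^2\varepsilon<a,
\end{equation}
and let $S$ be the operator of Appendix~\ref{averaging}, which averages over balls of radius $\varepsilon$. If $\dist(z,F)>2$, we can move $z$ to the origin and apply Proposition~\ref{mean estimate}, because $\D_{1/2}\subset B(0,2)$ and $B(0,\varepsilon)\subset\D_{1/8}$. By (ii), this shows that
\begin{equation}\label{SX}
SX\geq\log\delta-C\quad\text{on }\{P<\Gamma\}.
\end{equation}

Let $0\leq\eta\leq1$ be a smooth function which vanishes near $0$ and equals $1$ outside $B=B(0,1)$. For $0<t\leq1$ we set
\[
y=1-\frac{P+t}{\Gamma},\qquad \psi=\eta\sqrt\Gamma\,y_+^2.
\]
From now on constants may depend on all of the data, but not on $t$. The support of $\psi$ is a compact subset of $\{P<\Gamma\}$. By (i), we have $\psi\in C^1$ and $\psi^2\in C^2$, and the corresponding norms on $B$ are bounded independently of $t$.

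Both $\Gamma$ and $\Gamma y$ are harmonic near the support of $\psi$. Therefore, outside $B$,
\begin{equation}\label{subharmonic}
\Delta(\psi^2)=\Delta(\Gamma y_+^4)=12\,\Gamma y_+^2|\nabla y|^2\geq0.
\end{equation}
Since $\int\Delta(\psi^2)=0$, it follows that $\int|\Delta(\psi^2)|\leq C$. Together with \eqref{SX} and \eqref{subharmonic}, this gives
\begin{equation}\label{middle}
\int (SX)\,\Delta(\psi^2)\geq-C.
\end{equation}
Outside $B$, Young's inequality and \eqref{subharmonic} also give
\[
|\nabla\psi|^2\leq\frac{1+\varepsilon}{4}\,|\nabla\log\Gamma|^2\psi^2+\frac{1+\varepsilon^{-1}}{3}\,\Delta(\psi^2).
\]
By \eqref{Gamma}, we have $|\nabla\log\Gamma|^2\leq1+\varepsilon$ outside a fixed ball, and $\psi^2\leq\Gamma$ everywhere. Hence
\begin{equation}\label{energy}
\int|\nabla\psi|^2\leq\frac{(1+\varepsilon)^2}{4}\int\psi^2+C.
\end{equation}

We now use $\sqrt{S(\psi^2)}$ as the test function in \eqref{hyperbolic stability}. By Lemma~\ref{S properties}, the result is
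\[
a\int\psi^2+a\int(SX)\,\Delta(\psi^2)\leq\cosh^2\varepsilon\int|\nabla\psi|^2.
\]
Inserting \eqref{middle} and \eqref{energy}, we obtain $(a-a')\int\psi^2\leq C$. In view of \eqref{epsilon}, letting $t\downarrow0$ shows that
\[
\int_{\D\setminus B}\Gamma\Big(1-\frac P\Gamma\Big)_+^4<\infty.
\]
But by (iii) and Jensen's inequality, the mean of $(1-P/\Gamma)_+^4$ on each circle centred at $0$ is at least $\frac1{16}$. This contradicts \eqref{Gamma}. The case $a=\frac14$ is dealt with in the next example.
\end{proof}

\begin{example}\label{examples}
The hyperbolic plane with an open disc removed is $\frac14$-stable. It is not $\delta$-parabolic, since $\Gamma$ is bounded, harmonic and constant on each set $\{d=\delta\}$.

To see that $\delta$ must be positive, pull back the Euclidean metric by the universal covering $\D\to\mathbb C\setminus\{0,1\}$. Let $U_j$ be the components of the preimages of the punctured discs of radius $\frac13$ about $0$ and $1$. Remove from $U_j$ the part lying over the open disc of radius $r_j<\frac13$. What remains is a complete flat surface with boundary, immersed in a plane. As $r_j\to0$ the $j$th removed set shrinks to a point of $\partial\D$, so its harmonic measure at a fixed point tends to zero. If the $r_j$ decrease quickly enough, the boundary has harmonic measure less than one, and the surface is not parabolic.
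\end{example}

\section{An alternative proof in Euclidean space}\label{sec Euclidean}

Let $\Sigma\to\R^3$ be a complete, connected, two-sided, stable minimal immersion with nonempty boundary, and assume it is not flat. Let $u$ be a positive Jacobi field on its interior and set
\[
Q=|\nabla\log u|^2+\tfrac13|A|^2.
\]
By combining the Bochner formula with Simons' identity, Lynch~\cite[Theorem 1.1 and Section 4]{Lynch} showed that
\begin{equation}\label{BS}
\Delta\log Q\geq\frac65Q\quad\text{where }Q>0,
\qquad\text{and}\qquad
Q\leq\frac{C_1}{d^2},
\end{equation}
with $C_1$ universal. The zeros of $Q$ are isolated, since those of $A$ are. The function
\[
Z=\log\frac{C_1}{\delta^2Q}
\]
tends to $+\infty$ at these points, so it is superharmonic on the whole interior of $\Sigma$. In terms of $Z$, \eqref{BS} becomes
\begin{equation}\label{Z}
-\Delta Z\geq\frac65Q=\frac{6C_1}{5\delta^2}\,e^{-Z},\qquad Z\geq2\log\frac d\delta.
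\end{equation}

\begin{proof}[Proof of Theorem~\ref{Green}]
The Riesz decomposition on $W$ and \eqref{Z} give
\[
Z(o)\geq\frac65\int_WGQ+2\int_{\partial W}\log\frac d\delta\,d\mu.
\]
We now insert $Q\geq\frac13|A|^2$ on both sides.
\end{proof}

Let us explain how \eqref{Z} gives $\delta$-parabolicity directly. Start a Brownian motion $x_t$ at a point of $\{d>\delta\}$ where $Q>0$, and let $T$ be the first time it reaches $\{d=\delta\}$. It cannot explode before time $T$, because $\Sigma$ is complete and has bounded curvature on $\Sigma(\delta/2)$. By \eqref{Z}, the process $Z(x_{t\wedge T})$ is a nonnegative supermartingale, and
\[
\mathbb E\int_0^Te^{-Z(x_t)}\,dt<\infty.
\]
A nonnegative supermartingale almost surely has a finite limit, so the integral diverges almost surely on the event $\{T=\infty\}$. That event therefore has probability zero. By optional stopping, bounded harmonic functions on $\Sigma(\delta)$ are determined by their boundary values.

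\section{One-sided surfaces with compact boundary}\label{sec one sided}

We first show that one-sidedness is confined to a compact set. The use of harmonic one-forms as test functions is due to Ros~\cite{Ros}. In the presence of a boundary they have to be cut off, and the work lies in absorbing the resulting error.

\begin{proposition}\label{orientable ends}
A complete, connected, stable minimal surface $\Sigma\to\R^3$ with compact boundary is orientable outside a compact set.
\end{proposition}

\begin{proof}
Suppose not. Then $\Sigma$ is not flat, and contains infinitely many disjoint M\"obius bands. Attach a disc to each boundary circle and extend the metric smoothly. Let $\hat\Sigma$ be the orientable double cover of the result, with deck involution $\iota$. It is complete and connected, and has infinite genus, so its space of $L^2$ harmonic one-forms has infinite dimension. The Hodge star exchanges the forms which are even and odd under $\iota$. Hence the space $\mathcal H$ of odd $L^2$ harmonic one-forms also has infinite dimension.

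On the part of $\hat\Sigma$ lying over $\Sigma$, both $\nu$ and $A$ are odd. Stability says that the form
\[
I(Y,Y)=\int|\nabla Y|^2-|A|^2|Y|^2
\]
is nonnegative on odd functions with compact support in the interior of this part. We apply it componentwise to $\R^3$-valued functions. Given $\omega\in\mathcal H$, let $V$ be the dual vector field, viewed as an odd map into $\R^3$. As in \cite{Ros}, the Bochner formula and the Gauss and Codazzi equations give
\[
\Delta V+|A|^2V=2\langle\nabla\omega,A\rangle\nu,
\qquad
\Delta\nu+|A|^2\nu=0.
\]
Suppose $\chi$ and $f$ are even functions with compact support over the interior of $\Sigma$, and that $\chi=1$ on the support of $f$. Since $V\perp\nu$, integration by parts yields
\[
I(\chi V,\chi V)=\int|\nabla\chi|^2|\omega|^2,\qquad
I(f\nu,f\nu)=\int|\nabla f|^2,\qquad
I(\chi V,f\nu)=-2\int f\langle\nabla\omega,A\rangle.
\]
The Cauchy--Schwarz inequality for $I$ now gives
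\begin{equation}\label{dual estimate}
4\Big(\int f\langle\nabla\omega,A\rangle\Big)^2\leq\int|\nabla f|^2\int|\nabla\chi|^2|\omega|^2.
\end{equation}
Because $\hat\Sigma$ is complete and $\omega\in L^2$, we may take $\chi$ to be a fixed even function which vanishes near the attached discs and equals $1$ outside a compact set. We may also drop the requirement that $f$ is even, since $\langle\nabla\omega,A\rangle$ is even.

Choose a smooth compact domain $W\subset\hat\Sigma$ whose interior contains the support of $1-\chi$, and such that $A\neq0$ on $\partial W$. By unique continuation, restriction to $W$ is injective on $\mathcal H$. So there is a sequence $\omega_n\in\mathcal H$ which is orthonormal in $L^2(W)$, and hence tends weakly to zero there. Being harmonic, the $\omega_n$ tend to zero uniformly on compact subsets of the interior of $W$. We will show that they also tend to zero in $L^2$ near $\partial W$, which is a contradiction.

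Near a point of $\partial W$ there are isothermal coordinates in which $A=dx_1^2-dx_2^2$. Let $U$ be the intersection of the interior of $W$ with a small coordinate disc about that point. It is a Lipschitz domain on which $\chi=1$. Rellich's theorem gives $\omega_n\to0$ in $H^{-1}(U)$, and \eqref{dual estimate} gives $\langle\nabla\omega_n,A\rangle\to0$ in $H^{-1}(U)$.

On $U$ write $\omega_n=d\theta_n$, with $\theta_n$ harmonic. Up to a smooth positive factor and terms of order zero in $\omega_n$, the function $\langle\nabla\omega_n,A\rangle$ equals $\partial_1^2\theta_n-\partial_2^2\theta_n$. Therefore
\[
\partial_1^2\theta_n=-\partial_2^2\theta_n\to0\quad\text{in }H^{-1}(U).
\]
Every third derivative of $\theta_n$ is a first derivative of one of these two functions, so $\partial^2\omega_n\to0$ in $H^{-2}(U)$. Ne\v cas' inequality (see \cite{AmroucheGirault}) states that, on a bounded Lipschitz domain and for any integer $j$,
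\[
\|f\|_{H^j}\leq C\big(\|f\|_{H^{j-1}}+\|\partial f\|_{H^{j-1}}\big).
\]
Using it with $j=0$ and $j=-1$, we obtain
\[
\|\omega_n\|_{L^2(U)}\leq C\big(\|\omega_n\|_{H^{-1}(U)}+\|\partial^2\omega_n\|_{H^{-2}(U)}\big)\to0.
\]
Finitely many of the coordinate discs cover $\partial W$, so $\|\omega_n\|_{L^2(W)}\to0$. This is the required contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{one sided}]
Remove a large smooth compact domain from $\Sigma$. By Proposition~\ref{orientable ends}, this leaves finitely many components, each of which is two-sided. So we may assume that $\Sigma$ is two-sided and nonflat, with nonempty compact boundary. This is the case treated in \cite{FischerColbrie}, and it also follows from our results, as we now show.

For small $\delta$, the surface $\Sigma(\delta)$ is connected and has smooth compact boundary. Let $G$ be its Green's function, with pole at a point $o$ where $A\neq0$. Theorem~\ref{Green} and monotone convergence give $\int G|A|^2<\infty$. Choose $R>d(o)$, and let $c>0$ be a lower bound for $G$ on the compact set $\{d=R\}$. Theorem~\ref{main}, applied to $-G$ on $\Sigma(R)$, shows that $G\geq c$ there. Hence $\int_{\Sigma(R)}|A|^2<\infty$, and the rest of $\Sigma$ is relatively compact.
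\end{proof}

\appendix

\section{Divergent geodesics}\label{geodesics}

Let $(M,h)$ be a Riemannian manifold without boundary, and suppose $L=d_h(p)$ is finite. A unit-speed geodesic whose maximal forward interval of definition is bounded must be divergent, so $\exp_p$ is defined on the open ball of radius $L$.

Suppose it were defined on the closed ball. It would then be defined on a closed ball of some radius $L'>L$. By the Hopf--Rinow argument the closed metric ball of radius $L'$ would be compact, giving $d_h(p)\geq L'$, which is false. Hence some unit-speed geodesic $\gamma$ from $p$ has maximal interval $[0,L)$, and it is divergent.

If $\gamma$ failed to minimize on a subinterval, or if $d_h(\gamma(t))<L-t$ for some $t$, there would be a divergent path from $p$ of length less than $L$. So $\gamma$ has the properties used in Section~\ref{sec estimate}.

\section{Averaging on the hyperbolic plane}\label{averaging}

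Let $\kappa(z,\zeta)$ be a smooth nonnegative kernel on the hyperbolic plane which depends only on $\dist(z,\zeta)$, is supported where this distance is less than $\varepsilon$, and has integral one in each variable. Set $Sf(z)=\int\kappa(z,\cdot)f$.

\begin{lemma}\label{S properties}
The operator $S$ is symmetric, preserves integrals, and commutes with $\Delta$. If $\psi\in C^1$ has compact support, then $\sqrt{S(\psi^2)}$ is Lipschitz and
\[
\int\Big|\nabla\sqrt{S(\psi^2)}\Big|^2\leq\cosh^2\varepsilon\int|\nabla\psi|^2.
\]
\end{lemma}

\begin{proof}
The first two properties follow from Fubini's theorem, and the third from $\Delta_z\kappa=\Delta_\zeta\kappa$. Given a unit vector at $z$, let $Y$ be the Killing field which extends it and generates translation along the geodesic it determines. Then $|Y|\leq\cosh\varepsilon$ on $B(z,\varepsilon)$, and $Y(Sf)=S(Yf)$ because $S$ commutes with isometries. Thus $|\nabla Sf|\leq\cosh\varepsilon\;S|\nabla f|$. Taking $f=\psi^2$ and using Cauchy--Schwarz, we obtain
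\[
|\nabla S(\psi^2)|^2\leq4\cosh^2\varepsilon\;S(\psi^2)\,S(|\nabla\psi|^2).
\]
This gives the Lipschitz bound and, after integration, the stated inequality.
\end{proof}

\end{document}
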